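\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{main:sigma}{Theorem~\ref{thrm:sigma}}
\newtheorem*{main:johnson}{Theorem~\ref{thrm:johnson}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\BP}{\mathcal{P}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
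\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Finite presentability of the Johnson filtration, via BNSR-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
 We compute the BNSR-invariants $\Sigma^m$ of the Torelli group of a genus $g$ surface for all $m\le g-3$: each one is the whole character sphere. We deduce that the Johnson kernel is of type $\F_{g-3}$, as is every term of the Johnson filtration and of the lower central series of the Torelli group. In particular all of these groups are finitely presented for $g\ge5$, regardless of their depth in the filtration.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

Let $\Mod$ be the mapping class group of an oriented surface of genus $g$ that is closed, or has one marked point, or has one boundary component. The \emph{Torelli group} $\I$ is the kernel of the action of $\Mod$ on first homology. Letting $\Mod$ act instead on the nilpotent quotients of the fundamental group produces the \emph{Johnson filtration} $\I=J_1\ge J_2\ge\cdots$. The term $J_k$ contains the term $\gamma_k(\I)$ of the lower central series, and $J_2$, the \emph{Johnson kernel}, is the group generated by Dehn twists about separating curves.

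The group $\Mod$ is of type $\F_\infty$, but the finiteness properties of these normal subgroups have been slow to emerge. Johnson proved that $\I$ is finitely generated for $g\ge3$ \cite{johnson83}. The corresponding question for $J_2$ stayed open for more than thirty years, until Ershov and He answered it in large genus using the Bieri--Neumann--Strebel invariant $\Sigma^1(\I)$ \cite{ershov18}. Church, Ershov and Putman then showed that $J_2$ is finitely generated for $g\ge4$, and that $J_k$ is finitely generated for $k\ge3$ and $g\ge2k-1$ \cite{church22}. In the other direction, for a closed surface the homology group $H_{2g-3}(J_2)$ is not finitely generated \cite{gaifullin22}.

The next question is whether the $J_k$ are finitely presented. To our knowledge this has not been decided in the literature for any $k$ and any $g\ge3$. The closest results concern the first term or groups containing it. Gaifullin recently proved that $H_i(\I)$ is finitely generated for $i\le g-2$ \cite{gaifullin26a} and that $H_2(\I)$ is finitely generated for $g=3$ \cite{gaifullin26b}. In the parallel setting of $\Aut(F_n)$, Ershov proved finite presentability of some groups containing the Torelli subgroup \cite{ershov26}.

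Here we answer the question for all $k$ at once, when $g\ge5$. We do this by computing higher BNSR-invariants. We prove:

\begin{main:sigma}
 For $g\ge4$, the invariant $\Sigma^{g-3}(\I)$ is the whole character sphere $S(\I)$.
\end{main:sigma}

\begin{main:johnson}
 For $g\ge4$, every subgroup of $\I$ that contains a term of the lower central series of $\I$ is of type $\F_{g-3}$. In particular, for $g\ge5$ the Johnson kernel and all other terms of the Johnson filtration are finitely presented.
\end{main:johnson}

As a consequence, for $m\le g-3$, a subgroup of $\Mod$ containing some $\gamma_k(\I)$ is of type $\F_m$ exactly when its image in $\Sp_{2g}(\Z)$ is (Corollary~\ref{cor:classify}). For instance, framed mapping class groups of surfaces with one boundary component are finitely presented for $g\ge5$ (Corollary~\ref{cor:framed}). We do not decide finite presentability of the Johnson kernel for $g=3,4$.

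The strategy has parallels with Zaremsky's work on the BNSR-invariants of pure braid groups \cite{zaremsky17}. There, a character is in every $\Sigma^m$ if it is non-zero on the center. When the center dies, Morse theory on a complex of chains $x_0<\cdots<x_p\le x_0\Delta$ reduces the problem to the connectivity of subcomplexes of an open interval $(x,x\Delta)$. The complex of homologous curves on a surface has the same shape, with a deck transformation in the role of $\Delta$. Its simplex stabilizers in $\I$ contain central bounding pair maps, on which a generic character survives, except at the vertices. Morse theory lets us discard the vertices, at the price of understanding the interval $(x,x\Delta)$. The passage from generic characters to all characters, by Zariski density, is an idea from \cite{ershov18,church22}.

This argument needs as input that $\I$ itself is of type $\F_{g-3}$. We know of no published proof of that, so we include one. It starts from the two ingredients of Gaifullin's homological theorem, namely homologous curves and bounded generation, and adds a compactness argument based on the centrality of $K_2$.

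Section~\ref{sec:invs} contains the general results on BNSR-invariants that we need, and Section~\ref{sec:morse} the Morse theory. Characters of Torelli groups are discussed in Section~\ref{sec:gps}, and the complex in Section~\ref{sec:cpx}. Section~\ref{sec:torelli} supplies the input on $\I$, and Section~\ref{sec:results} proves the main results.


\section{BNSR-invariants}\label{sec:invs}

A group $G$ is of \emph{type $\F_m$} if it has a classifying space $BG$ with finite $m$-skeleton. So $\F_1$ means finitely generated and $\F_2$ means finitely presented. A \emph{character} is a homomorphism $\chi\colon G\to\R$, and it is \emph{discrete} if its image is infinite cyclic. The classes $[\chi]$ of non-zero characters up to positive scaling form the \emph{character sphere} $S(G)$.

Suppose $G$ is of type $\F_m$, and let it act freely and cocompactly on an $(m-1)$-connected complex. A character $\chi$ gives an equivariant height function on this complex, and $\Sigma^m(G)$ consists of those $[\chi]$ for which the filtration by superlevel sets is essentially $(m-1)$-connected. We will use the invariants only through the following properties.

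\begin{cit}\cite{bieri87,bieri88,renz88}\label{cit:sig}
 Let $G$ be of type $\F_m$. Then $\Sigma^m(G)$ is open in $S(G)$ and invariant under $\Aut(G)$. A subgroup $H\ge[G,G]$ is of type $\F_m$ if and only if $[\chi]\in\Sigma^m(G)$ for all non-zero $\chi$ with $\chi(H)=0$.
\end{cit}

\begin{cit}\cite[Section~7.2]{geoghegan08}\label{cit:ext}
 Type $\F_m$ is a commensurability invariant. If $N$ is a normal subgroup of $G$ of type $\F_m$, then $G$ is of type $\F_m$ if and only if $G/N$ is.
\end{cit}

These facts already allow us to pass from abelian quotients to nilpotent ones.

\begin{lemma}\label{lem:nilpotent}
 Let $G$ be of type $\F_m$ with $\Sigma^m(G)=S(G)$. Then every subgroup of $G$ containing some $\gamma_k(G)$ is of type $\F_m$.
\end{lemma}

\begin{proof}
 Subgroups of finitely generated nilpotent groups are of type $\F_\infty$. So by Citation~\ref{cit:ext} it is enough to treat a normal subgroup $N$ with $Q=G/N$ nilpotent. We induct on the Hirsch length of $[Q,Q]$. If it is zero then $N$ has finite index in $N[G,G]$, and Citation~\ref{cit:sig} applies.

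 Otherwise let $c\ge2$ be largest with $\gamma_c(Q)$ infinite. Replacing $N$ by a finite extension, we may assume $\gamma_{c+1}(Q)=1$. Then there are $x\in Q$ and $y\in\gamma_{c-1}(Q)$ such that $z=xyx^{-1}y^{-1}$ is central of infinite order. We have $\langle y,z\rangle\cong\Z^2$, since $x$ conjugates $y^az^b$ to $y^az^{a+b}$. Let $N_1$ and $M$ be the preimages in $G$ of $\langle z\rangle$ and $\langle y,z\rangle$. By induction $N_1$ is of type $\F_m$, and hence so is $M$.

 Let $\chi$ be a non-zero character of $M$ vanishing on $N$. If $\chi(z)=0$ then $[\chi]\in\Sigma^m(M)$, because $N_1$ is of type $\F_m$. In general, conjugation by a lift of $x^n$ changes $(\chi(y),\chi(z))$ to $(\chi(y)+n\chi(z),\chi(z))$. So the $\Aut(M)$-orbit of $[\chi]$ has in its closure a class of the first kind. By openness $[\chi]\in\Sigma^m(M)$, and therefore $N$ is of type $\F_m$.
\end{proof}

\subsection{Small sets of relations}\label{sec:small}

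Let $m\ge2$ and let $N$ be of type $\F_{m-1}$. Choose a classifying space $B$ for $N$ with one vertex and with finite $(m-1)$-skeleton $X$, and put
$$K=\ker\bigl(\pi_{m-1}(X)\to\pi_{m-1}(B)\bigr)\text{.}$$
Call a subgroup of $K$ \emph{closed} if it is invariant under $\pi_1(X)$. The \emph{closure} of a subset of $K$ is the smallest closed subgroup containing it. A subset is \emph{small} if it lies in the closure of a finite set.

If $K$ is small then it can be killed by finitely many $m$-cells, so $N$ is of type $\F_m$. Also, for any finite subcomplex $B'\supseteq X$ of $B$, the kernel of $\pi_{m-1}(X)\to\pi_{m-1}(B')$ is small, since it is the closure of the attaching maps of the $m$-cells of $B'$.

\begin{observation}\label{obs:small}
 Suppose the inclusion $X\to B$ is homotopic to a composite $X\to Y\to D\to B$, where $D$ is a finite complex. Then the kernel of $\pi_{m-1}(X)\to\pi_{m-1}(Y)$ is small.
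\end{observation}

\begin{proof}
 Some finite subcomplex $B'\supseteq X$ contains the images of $D$ and of the homotopy. The kernel in question dies in $B'$.
\end{proof}

\subsection{Centers of stabilizers}

A character that is non-zero on the center lies in $\Sigma^m$ \cite[Lemma~2.1]{meier01}, and such information can be assembled from the stabilizers of a cocompact action \cite{meier98}. Our actions are not cocompact and we have no control over the finiteness properties of the stabilizers, so we need the following variant. Given a map $A\to BG$ and an epimorphism $\chi\colon G\to\Z$, write $A_\chi\to B(\ker\chi)$ for the induced map of infinite cyclic covers.

\begin{proposition}[Local centers survive]\label{prop:center}
 Let $G$ act on an $(m-1)$-connected simplicial complex $C$. Suppose that the stabilizer $G_\sigma$ of each simplex $\sigma$ fixes $\sigma$ pointwise and has a central element $\zeta_\sigma$ of infinite order. Let $A\to BG$ be a map from a finite complex of dimension at most $m$. Then there are finitely many simplices $\sigma_1,\dots,\sigma_n$ with the following property. For every epimorphism $\chi\colon G\to\Z$ that is non-zero on all the $\zeta_{\sigma_i}$, the map $A_\chi\to B(\ker\chi)$ factors up to homotopy through a finite complex.
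\end{proposition}

\begin{proof}
 The Borel construction $Z=EG\times_G C$ fibers over $BG$ with fiber $C$, so $A\to BG$ lifts to $Z$. Up to homotopy, $Z$ is a CW-complex built by attaching one copy of $BG_\sigma\times D^p$ along $BG_\sigma\times S^{p-1}$ for each orbit of $p$-simplices, in order of increasing $p$. Any models of the $BG_\sigma$ may be used here \cite[Section~6.1]{geoghegan08}. We take $BG_\sigma$ to be the circle bundle over $B(G_\sigma/\langle\zeta_\sigma\rangle)$ given by the central extension, so that the fiber represents $\zeta_\sigma$.

 Every compact subset of $BG_\sigma$ lies in the restriction $Y_\sigma$ of this bundle to a finite subcomplex of the base. Choosing such $Y_\sigma$ by descending induction on $\dim\sigma$, we find a subcomplex $Z'$ of $Z$ that contains the image of $A$ and is built by attaching finitely many pieces $Y_{\sigma_i}\times D^{p_i}$ along $Y_{\sigma_i}\times S^{p_i-1}$.

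 If $\chi(\zeta_{\sigma_i})\ne0$, then $(Y_{\sigma_i})_\chi$ is a bundle with fiber $\R$ over a finite cover of a finite complex, so it has finite homotopy type. If this holds for all $i$, then $Z'_\chi$ is obtained from spaces of finite homotopy type by finitely many homotopy pushouts. Thus $Z'_\chi$ has finite homotopy type, and our map factors through it.
\end{proof}

\begin{corollary}\label{cor:center}
 Let $G$ and $C$ be as in Proposition~\ref{prop:center}, with $m\ge1$, and suppose $G$ is of type $\F_m$. Then there are finitely many simplices $\sigma_1,\dots,\sigma_n$ such that $\ker\chi$ is of type $\F_m$ for every discrete $\chi$ that is non-zero on all the $\zeta_{\sigma_i}$.
\end{corollary}

\begin{proof}
 Take $A$ to be a finite $m$-skeleton of $BG$, and put $N=\ker\chi$. The map $A_\chi\to BN$ is $m$-connected and factors through a finite complex, so $N$ is finitely generated. Suppose $N$ is of type $\F_{k-1}$ with $2\le k\le m$, and define $X$ and $K$ as in Subsection~\ref{sec:small} with $k$ in place of $m$. The inclusion $X\to BN$ lifts to $A_\chi$ up to homotopy, and all of $K$ dies in $A_\chi$. By Observation~\ref{obs:small}, $K$ is small, so $N$ is of type $\F_k$.
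\end{proof}


\section{Morse theory}\label{sec:morse}

For a complex $Y$, let $c(Y)$ be the largest $k\le\infty$ such that $Y$ is $(k-2)$-connected. Thus $c(\emptyset)=0$ and $c(S^{p-1})=p$, and joins satisfy $c(Y*Y')\ge c(Y)+c(Y')$. We identify a poset with its geometric realization.

Let $Y'$ be a full subcomplex of a simplicial complex $Y$. By a \emph{Morse function} on $(Y,Y')$ we mean a bounded integer-valued function on the vertices outside $Y'$ that takes different values on adjacent vertices. The \emph{descending link} of such a vertex is the part of its link spanned by vertices that lie in $Y'$ or have smaller value. The following is a form of the Morse Lemma of Bestvina and Brady \cite{bestvina97}.

\begin{lemma}[Morse Lemma]\label{lem:morse}
 If every descending link has $c\ge k$, then
 $$c(Y')\ge\min\{c(Y),k\}\qquad\text{and}\qquad c(Y)\ge\min\{c(Y'),k+1\}\text{.}$$
\end{lemma}

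\begin{proof}
 We get $Y$ from $Y'$ by coning off descending links, one level at a time. These links are $(k-2)$-connected, so the inclusion $Y'\to Y$ is $(k-1)$-connected.
\end{proof}


\section{Torelli groups}\label{sec:gps}

From now on $g\ge4$. Let $S_g$ be the closed oriented surface of genus $g$, and let $S_g^1$ be the surface with one boundary component. Write $\I_g$, $\I_{g,1}$ and $\I_g^1$ for the Torelli groups in the closed, marked and bordered cases, and similarly for $\Mod$. The natural maps from $\I_g^1$ to $\I_{g,1}$ and to $\I_g$ are onto. Their kernels are $\Z$ and the fundamental group of the unit tangent bundle of $S_g$, and both are of type $\F_\infty$ \cite{farb12}.

Put $H=H_1(S_g)=H_1(S_g^1)$, with symplectic basis $a_1,b_1,\dots,a_g,b_g$ and $\omega=\sum a_i\wedge b_i$. The Dehn twist $T_\gamma$ about a curve of class $v$ acts on $H$ by the \emph{transvection} $t_v$. Suppose $\gamma$ and $\gamma'$ are disjoint curves in $S_g^1$ of class $v\ne0$, and together they bound a subsurface of genus $k$. Then $T_\gamma T_{\gamma'}^{-1}$ lies in $\I_g^1$ and is called a \emph{bounding pair map of genus $k$}.

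\begin{cit}\cite{johnson80,johnson83,johnson85}\label{cit:johnson}
 The groups $\I_g$ and $\I_g^1$ are finitely generated. There is a $\Mod_g^1$-equivariant homomorphism $\tau\colon\I_g^1\to\bigwedge^3H$ inducing an isomorphism on real homology in degree one. In a suitable symplectic basis, a bounding pair map of genus $k$ is sent to $\pm a_g\wedge\sum_{i\le k}a_i\wedge b_i$.
\end{cit}

\subsection{Characters}

Using $\tau$ and the intersection form, we identify $\Hom(\I_g^1,\R)$ with $\bigwedge^3H_\R$, where $H_\R=H\otimes\R$. Conjugation by $\Mod_g^1$ then acts on characters through the usual action of $\Sp_{2g}(\Z)$, and non-zero rational vectors give discrete characters.

As a representation of $\Sp_{2g}(\R)$ we have $\bigwedge^3H_\R=V\oplus(\omega\wedge H_\R)$, where $V$ is the kernel of contraction with the intersection form. The two summands are irreducible and non-isomorphic. Since $\Sp_{2g}(\Z)$ is Zariski dense, they are the only proper non-zero $\Sp_{2g}(\Z)$-invariant subspaces. The next two lemmas adapt arguments from \cite{ershov18,church22}.

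\begin{lemma}\label{lem:generic}
 Let $\zeta_1,\dots,\zeta_n\in\I_g^1$ be bounding pair maps, each of genus between $1$ and $g-2$. Every non-zero character has an $\Sp_{2g}(\Z)$-translate that is non-zero on all the $\zeta_i$.
\end{lemma}

\begin{proof}
 Consider $a_g\wedge\sum_{i\le k}a_i\wedge b_i$ with $1\le k\le g-2$. It is not in $V$, since its contraction is a non-zero multiple of $a_g$. It is not in $\omega\wedge H_\R$, since its coefficients on $a_g\wedge a_1\wedge b_1$ and $a_g\wedge a_{g-1}\wedge b_{g-1}$ differ. So the orbit of each $\tau(\zeta_i)$ spans $\bigwedge^3H_\R$. For $\chi\ne0$, each function $q\mapsto(q\chi)(\zeta_i)$ is therefore a non-zero polynomial function on $\Sp_{2g}$. This variety is irreducible, so the product of these functions is non-zero, and by Zariski density it is non-zero at some integer point.
\end{proof}

\begin{lemma}\label{lem:discrete}
 Every non-empty closed $\Sp_{2g}(\Z)$-invariant subset $Z$ of $S(\I_g^1)$ contains the class of a discrete character.
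\end{lemma}

\begin{proof}
 For $v\in H$, the operator $D_v=t_v-1$ on $\bigwedge^3H_\R$ has square zero, so $t_v^n\xi=\xi+nD_v\xi$. Letting $n\to\infty$, we see that if $[\xi]\in Z$ and $D_v\xi\ne0$ then $[D_v\xi]\in Z$.

 The operator $D_{a_1}D_{a_2}D_{a_3}$ sends $b_1\wedge b_2\wedge b_3$ to $\pm a_1\wedge a_2\wedge a_3$ and kills the other basis monomials. So we are done if some $\xi$ with $[\xi]\in Z$ has non-zero coefficient on $b_1\wedge b_2\wedge b_3$. If not, then $Z$ spans an invariant subspace not containing $V$, so it contains some $[\omega\wedge y]$. Choose $v\in H$ with non-zero intersection with $y$. Then $D_v(\omega\wedge y)$ is a non-zero multiple of the rational vector $\omega\wedge v$.
\end{proof}


\section{The complex}\label{sec:cpx}

Fix a primitive class $v\in H$. The \emph{complex of homologous curves} $C_v$, introduced by Putman \cite{putman08}, has a vertex for each isotopy class of oriented simple closed curves in $S_g$ of class $v$. Vertices span a simplex if they have disjoint representatives. Let $C_v^1$ be the complex defined in the same way for $S_g^1$.

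\begin{cit}\label{cit:homologous}
 The complex $C_v$ is $(g-3)$-acyclic \cite{minahan23}, and it is simply connected for $g\ge4$ \cite{oneconn26}. Hence it is $(g-3)$-connected for $g\ge4$.
\end{cit}

A $p$-simplex cuts the surface into $p+1$ cyclically arranged pieces. In the infinite cyclic cover dual to $v$, with deck transformation $\Delta$, it appears as a chain of curves $\gamma_0<\cdots<\gamma_p<\gamma_0\Delta$. So the link of a vertex $\gamma$ is the open interval $(\gamma,\gamma\Delta)$, just as in the complex used in \cite{zaremsky17}.

\begin{observation}\label{obs:pure}
 Suppose a mapping class fixes $v$, acts trivially on $v^\perp/v$, and stabilizes a simplex of $C_v$ or $C_v^1$. Then it fixes every curve of the simplex, and so it commutes with the twists about these curves.
\end{observation}

\begin{proof}
 The mapping class rotates the cycle of pieces. There is at least one piece of positive genus, and such pieces carry distinct non-zero summands of $v^\perp/v$. Hence the rotation is trivial.
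\end{proof}

\subsection{The open interval}

To analyze $(\gamma,\gamma\Delta)$ by induction we need a larger family of posets. Let $R$ be a compact connected oriented surface of genus $h$, whose boundary circles are divided into $b^-\ge1$ \emph{lower} and $b^+\ge1$ \emph{upper} ones. Let $\Lk(R)$ be the set of isotopy classes of curves $y$ that cut $R$ into a \emph{lower part} containing the lower circles and an \emph{upper part} containing the upper circles, with neither part an annulus. Write $y<y'$ if $y\ne y'$ and $y$ can be isotoped into the lower part of $y'$. The genus of the lower part is strictly increasing along chains.

Put $\varepsilon^\pm=0$ if $b^\pm=1$ and $\varepsilon^\pm=1$ otherwise. Mark two points on the lower boundary, on different circles if $b^-\ge2$. Let $\A(R)$ be the complex of isotopy classes of systems of arcs joining the two points, with disjoint interiors and connected complement.

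\begin{cit}\cite[Theorem~1.4]{harer85}\label{cit:harer}
 The complex $\A(R)$ is $(2h-2+\varepsilon^-)$-connected, that is, $c(\A(R))\ge2h+\varepsilon^-$. (See also \cite{wahl13}.)
\end{cit}

The next proof is a nerve argument of the kind used for splitting complexes in \cite{galatius19}, written as two applications of the Morse Lemma.

\begin{lemma}\label{lem:interval}
 We have $c(\Lk(R))\ge d(R)$, where $d(R)=h+\varepsilon^-+\varepsilon^+-1$.
\end{lemma}

\begin{proof}
 We induct on the negative of the Euler characteristic of $R$. There is nothing to prove if $d(R)\le0$. Write $\Lk=\Lk(R)$ and $d=d(R)$, and let $\A$ be the poset of simplices of $\A(R)$. Extend the two orders to $M=\A\sqcup\Lk$ by declaring $\rho<y$ when the arc system $\rho$ can be isotoped into the lower part of $y$.

 First we build $M$ from $\A$, adding the curves $y$ in order of decreasing genus $j$ of their lower part. Let $R^-$ and $R^+$ be the lower and upper parts of $y$. An arc system in $R^-$ has connected complement in $R$ if and only if it does in $R^-$. So the descending link of $y$ is $\A(R^-)*\Lk(R^+)$. By Citation~\ref{cit:harer} and induction, it has
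 $$c\ge(2j+\varepsilon^-)+(h-j+\varepsilon^+-1)\ge d\text{.}$$
 Also $c(\A)\ge2h+\varepsilon^-\ge d$. The Morse Lemma gives $c(M)\ge d$.

 Now we build $M$ from $\Lk$, adding the simplices $\rho$ in order of increasing dimension $p$. The descending link of $\rho$ is $S^{p-1}*\Lk_\rho$, where $\Lk_\rho=\{y\in\Lk\mid\rho<y\}$. Let $R_\rho$ be the connected surface obtained by cutting along $\rho$, with the same upper circles as $R$, and let $h_\rho$ be its genus. Each cut lowers the genus by at most one, and the first cut does not lower it if $b^-\ge2$. Hence
 $$h_\rho\ge h-p-1+\varepsilon^-\text{,}\qquad\text{that is,}\qquad p+h_\rho+\varepsilon^+\ge d\text{.}$$
 There are three cases.
 \begin{itemize}
  \item If $R_\rho$ has at least two lower circles, then $\Lk_\rho=\Lk(R_\rho)$, which has $c\ge h_\rho+\varepsilon^+$ by induction.
  \item If $R_\rho$ has one lower circle and is not an annulus, then a curve parallel to that circle is the minimum of $\Lk_\rho$. So $\Lk_\rho$ is contractible.
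  \item If $R_\rho$ is an annulus, then $h_\rho=\varepsilon^+=0$, so $p\ge d$.
 \end{itemize}
 In each case the descending link has $c\ge d$. The Morse Lemma gives $c(\Lk)\ge d$.
\end{proof}

\subsection{Discarding the vertices}

Let $\BP$ be the poset of simplices of $C_v$ of dimension at least one. Capping the boundary of $S_g^1$ with a disk gives a simplicial map $\Pi\colon C_v^1\to C_v$. Let $\BP^1$ be the poset of simplices $\sigma$ of $C_v^1$ with $\Pi(\sigma)\in\BP$.

\begin{cit}\cite{kent09}\label{cit:trees}
 The fiber of $\Pi$ over an interior point of any simplex of $C_v$ is a tree.
\end{cit}

\begin{proposition}\label{prop:bp}
 The poset $\BP^1$ is $(g-4)$-connected. The stabilizer in $\I_g^1$ of any simplex of its realization fixes that simplex pointwise, and has in its center a bounding pair map of genus between $1$ and $g-2$.
\end{proposition}

\begin{proof}
 The realization of $\BP$ is a full subcomplex of the barycentric subdivision of $C_v$. The remaining vertices are the original vertices $\gamma$ of $C_v$, and no two of them are adjacent, so a constant function is a Morse function. The descending link of $\gamma$ is a subdivision of $\Lk(R)$, where $R$ is $S_g$ cut along $\gamma$. Here $h=g-1$ and $b^\pm=1$, so the link has $c\ge g-2$ by Lemma~\ref{lem:interval}. Since $c(C_v)\ge g-1$, the Morse Lemma gives $c(\BP)\ge g-2$.

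 For $\sigma\in\BP$, the poset $\{\sigma'\in\BP^1\mid\Pi(\sigma')\supseteq\sigma\}$ deformation retracts onto the subposet where $\Pi(\sigma')=\sigma$, by discarding the curves that do not map into $\sigma$. That subposet realizes the fiber of $\Pi$ over the barycenter of $\sigma$, so it is contractible by Citation~\ref{cit:trees}. By Quillen's fiber lemma \cite[Proposition~1.6]{quillen78}, $\BP^1\simeq\BP$.

 The stabilizer of a chain $\sigma_0<\cdots<\sigma_k$ in $\BP^1$ fixes each $\sigma_i$. Choose curves $\gamma,\gamma'\in\sigma_0$ that are not isotopic in $S_g$. They cut $S_g$ into two pieces of positive genus, with total genus $g-1$. So $T_\gamma T_{\gamma'}^{-1}$ has genus between $1$ and $g-2$, and it is central in the stabilizer by Observation~\ref{obs:pure}.
\end{proof}


\section{Finiteness for the first term}\label{sec:torelli}

To apply Corollary~\ref{cor:center} to $\I_g^1$ we need the following.

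\begin{proposition}\label{prop:torelli}
 The groups $\I_g$, $\I_{g,1}$ and $\I_g^1$ are of type $\F_{g-2}$.
\end{proposition}

By Citation~\ref{cit:ext} it suffices to treat $N=\I_g$, which is of type $\F_1$ by Citation~\ref{cit:johnson}. For the rest of this section we fix $2\le m\le g-2$ and assume that $N$ is of type $\F_{m-1}$. We take $B$, $X$ and $K$ as in Subsection~\ref{sec:small}, and our goal is to show that $K$ is small. Put $G=\Mod_g$ and $Q=\Sp_{2g}(\Z)$. Both are of type $\F_\infty$ \cite{ivanov02,borel73}.

\subsection{An action up to small errors}

For each $q\in Q$ choose a lift $\tilde q\in G$, so that inverse elements of infinite order get inverse lifts. Choose a cellular map $f_q\colon B\to B$ inducing conjugation by $\tilde q$ on $N$. It restricts to $X$ and induces an endomorphism of $\pi_{m-1}(X)$ preserving $K$, which we also call $f_q$.

A \emph{word} is a finite sequence $w=q_1\cdots q_n$ of elements of $Q$, and its \emph{value} is their product in $Q$. Put $\tilde w=\tilde q_1\cdots\tilde q_n$ and $f_w=f_{q_1}\circ\cdots\circ f_{q_n}$. For a closed $L\le K$ define
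$$Lw=\{k\in K\mid f_w(k)\in L\}\text{.}$$
This is again closed, and we obtain an inclusion-preserving right action of the monoid of words on the closed subgroups.

\begin{lemma}\label{lem:error}
 Let $w$ and $w'$ have the same value, and let $a\in\pi_1(X)$ represent $\tilde w(\tilde w')^{-1}\in N$. There is a finite $E\subseteq K$ such that $f_w(k)\equiv a\cdot f_{w'}(k)$ modulo the closure of $E$, for all $k\in\pi_{m-1}(X)$. In particular $Lw=Lw'$ for all closed $L\supseteq E$.
\end{lemma}

\begin{proof}
 As $B$ is aspherical, the maps $f_w,f_{w'}\colon X\to B$ are homotopic by a homotopy that moves the base point along $a$. The homotopy takes place in a finite subcomplex $B'\supseteq X$. Let $E$ consist of the attaching maps of the $m$-cells of $B'$.
\end{proof}

We call $E$ an \emph{error set} for the pair $(w,w')$. Everything below is aimed at choosing error sets uniformly.

\begin{definition}[Tame]
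 Let $Y=Y^{-1}$ be a finite subset of $Q$. A closed $L$ is \emph{$Y$-stable} if $Ly=L$ for all $y\in Y$. The subgroup $\langle Y\rangle$ is \emph{tame} if every finite subset of $K$ lies in a small $Y$-stable closed subgroup.
\end{definition}

If $q\in\langle Y\rangle$, then by Lemma~\ref{lem:error} every $Y$-stable $L$ containing a suitable finite set satisfies $Lq=L$. So tameness does not depend on $Y$, and it passes to finitely generated subgroups.

\begin{lemma}\label{lem:transvection}
 For primitive $v\in H$, the subgroup $\langle t_v\rangle$ is tame.
\end{lemma}

\begin{proof}
 Let $y=t_v^{\pm1}$ and let $E\subseteq K$ be finite. We first show that $E_y=\bigcup_{n\ge0}f_y^n(E)$ is small. Let $G_v$ be the preimage of $\langle t_v\rangle$ in $G$, and $\chi\colon G_v\to\Z$ the epimorphism with kernel $N$. The mapping torus of $f_y\colon B\to B$ is a model for $BG_v$. Let $A$ be the mapping torus of $f_y\colon X\to X$, with $m$-cells attached to the fiber $X$ along the elements of $E$. This is a finite complex of dimension at most $m$, and it maps to $BG_v$. The cover $A_\chi$ is a mapping telescope, with these cells attached at every level. Hence all of $E_y$ dies under the inclusion $X\to A_\chi$ at level zero.

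 The group $G_v$ acts on $C_v$, which is $(m-1)$-connected. By Observation~\ref{obs:pure}, the stabilizer of a simplex containing $\gamma$ fixes the simplex pointwise and has $T_\gamma$ in its center, and $\chi(T_\gamma)\ne0$. By Proposition~\ref{prop:center}, the map $A_\chi\to B$ factors through a finite complex. So $E_y$ is small by Observation~\ref{obs:small}.

 Now assume $E$ contains error sets comparing $yy^{-1}$ and $y^{-1}y$ with the empty word. Let $L$ be the closure of $E_y\cup E_{y^{-1}}$, which is small. Since $Lyy^{-1}=L$, the map $f_y$ sends both $E_y$ and $E_{y^{-1}}$ into $L$, so $L\subseteq Ly$. Likewise $L\subseteq Ly^{-1}$. Then $Ly\subseteq Ly^{-1}y=L$, so $Ly=L$, and symmetrically $Ly^{-1}=L$.
\end{proof}

\begin{lemma}\label{lem:normalize}
 If $\langle Y\rangle$ and $\langle q\rangle$ are tame and $q$ normalizes $\langle Y\rangle$, then $\langle Y,q\rangle$ is tame.
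\end{lemma}

\begin{proof}
 For $\eta=q^{\pm1}$ and $y\in Y$, choose a word $u$ in $Y$ such that $\eta y$ and $u\eta$ have the same value. Let $E$ be any finite set containing error sets for these pairs, and for $\eta\eta^{-1}$ and the empty word. Choose a small $\{q^{\pm1}\}$-stable closed $L_1\supseteq E$. Intersections of $Y$-stable closed subgroups are $Y$-stable, so there is a smallest one containing $L_1$, say $L_2$, and it is small.

 We have $(L_2\eta)y=L_2u\eta=L_2\eta$, so $L_2\eta$ is $Y$-stable. It also contains $L_1\eta=L_1$. Hence $L_2\subseteq L_2\eta$ for both choices of $\eta$, and as in the previous proof equality follows.
\end{proof}

\subsection{Uniform errors}

The group $Q$ is the simply connected Chevalley group of type $C_g$ over $\Z$. For a root $\alpha$ let $x_\alpha\in Q$ be the root element with parameter $1$. We call the elements $x_\alpha^{\pm1}$ \emph{letters}. For $s\in\Z$, the \emph{syllable} $x_\alpha^s$ is the word consisting of $|s|$ copies of the appropriate letter. Let $W_j$ be the set of words that are products of at most $j$ syllables.

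For a commutative ring $\mathcal O$, the \emph{Steinberg group} $\St(\mathcal O)$ of type $C_g$ has generators $x_\alpha(s)$ for $s\in\mathcal O$, and relations
\begin{gather*}
 x_\alpha(0)=1\text{,}\qquad x_\alpha(s)x_\alpha(s')=x_\alpha(s+s')\text{,}\\
 x_\alpha(s)x_\beta(s')=\Bigl(\prod_{i,j>0}x_{i\alpha+j\beta}\bigl(n_{\alpha\beta ij}\,s^i(s')^j\bigr)\Bigr)x_\beta(s')x_\alpha(s)\qquad(\alpha\ne\pm\beta)\text{,}
\end{gather*}
where the $n_{\alpha\beta ij}$ are fixed integers. This is also a presentation of $\St(\mathcal O)$ as a monoid. For $\mathcal O=\Z$, we read each relation as a pair of words by replacing $x_\alpha(s)$ with the syllable $x_\alpha^s$.

\begin{cit}\cite{tavgen91}\label{cit:tavgen}
 There is an $r$ such that every element of $Q$ is the value of a word in $W_r$.
\end{cit}

\begin{cit}\cite{lavrenov15}\label{cit:k2}
 For $g\ge4$ and any commutative ring $\mathcal O$, the kernel of the natural map $\St(\mathcal O)\to\Sp_{2g}(\mathcal O)$ is central.
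\end{cit}

For a long root, $x_\alpha$ is $t_a^{\pm1}$ for some basis vector $a$. For a short root, it lies in the abelian group $\langle t_a,t_b,t_{a+b}\rangle$ for two basis vectors with zero intersection. By Lemmas~\ref{lem:transvection} and~\ref{lem:normalize}, every $\langle x_\alpha\rangle$ is tame. Any small set therefore lies in a small closed subgroup preserved by $f_{x_\alpha^s}$ for all $s$. Since there are finitely many roots, induction on $j$ gives:
\begin{equation}\label{eq:bounded}
 \text{if $E$ is small, then $\textstyle\bigcup_{u\in W_j}f_u(E)$ is small.}
\end{equation}

Call a family of pairs of words $(w,w')$ \emph{uniform} if there is one finite set $E$ such that $Lw=Lw'$ for all pairs in the family and all closed $L\supseteq E$.

\begin{lemma}\label{lem:steinberg}
 Fix $n$. The pairs $(w,w')$ such that $w$ can be transformed into $w'$ using Steinberg relations, passing only through products of at most $n$ syllables, form a uniform family.
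\end{lemma}

\begin{proof}
 For roots $\alpha\ne-\beta$, let $Y$ consist of the letters $x_{i\alpha+j\beta}^{\pm1}$ with $i,j\ge0$. The group $\langle Y\rangle$ is nilpotent. It is tame by Lemma~\ref{lem:normalize}, adding the roots in order of decreasing $i+j$. Take a finite monoid presentation of it on $Y$, and a small $Y$-stable closed $L_0$ containing error sets for the defining relations. If $L\supseteq L_0$ is closed and $u$ is a word in $Y$, then $Lu\supseteq L_0u=L_0$. So applying a defining relation anywhere inside a word $w$ in $Y$ does not change $Lw$. Thus $Lw=Lw'$ for any two words in $Y$ with the same value.

 There are finitely many pairs of roots, so the family of all Steinberg relations is uniform, say with finite set $E$. By \eqref{eq:bounded} there is a finite set $E'$ such that $Lu\supseteq E$ for all closed $L\supseteq E'$ and all $u\in W_n$. For such $L$, applying a Steinberg relation after a prefix $u\in W_n$ does not change $Lw$.
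\end{proof}

The passage to an infinite product of rings in the next proof is in the spirit of the compactness arguments of Carter, Keller and Paige; see \cite{morris07}.

\begin{lemma}\label{lem:central}
 Fix $j$. The pairs $(zy,yz)$, where $y$ is a letter and $z\in W_j$ has value $1$, form a uniform family.
\end{lemma}

\begin{proof}
 By Lemma~\ref{lem:steinberg}, it is enough to find one $n$ such that every such $zy$ can be transformed into $yz$ through products of at most $n$ syllables. Suppose there is a counterexample $(z_n,y_n)$ for each $n$. Passing to a subsequence, we may assume that $y_n=y$ is constant and that $z_n=x_{\alpha_1}^{s_{1,n}}\cdots x_{\alpha_j}^{s_{j,n}}$ for fixed roots $\alpha_i$.

 Let $\mathcal O=\Z^\N$ and $s_i=(s_{i,n})_n\in\mathcal O$. The element $z=x_{\alpha_1}(s_1)\cdots x_{\alpha_j}(s_j)$ of $\St(\mathcal O)$ maps to the identity matrix, so it commutes with $y$ by Citation~\ref{cit:k2}. Hence some finite sequence of relations over $\mathcal O$ transforms $zy$ into $yz$. Projecting to the coordinates, we can transform every $z_ny$ into $yz_n$ with a number of syllables bounded independently of $n$. This is a contradiction.
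\end{proof}

\subsection{Compactness}

We need one more ingredient, namely that $K$ is finitely generated once the maps $f_w$ are allowed. For $m=2$ this comes from the asymmetric 1-2-3 Theorem.

\begin{cit}\cite{bridson13}\label{cit:123}
 Let $G_1\to Q$ and $G_2\to Q$ be epimorphisms, with $G_1$ and $G_2$ finitely presented and $Q$ of type $\F_3$. If one of the kernels is finitely generated, then the fiber product $G_1\times_QG_2$ is finitely presented.
\end{cit}

\begin{lemma}\label{lem:equivariant}
 There is a finite $E_0\subseteq K$ such that $K$ is the closure of $\bigcup_wf_w(E_0)$, where $w$ ranges over all words in the letters.
\end{lemma}

\begin{proof}
 For finite $E\subseteq K$, let $L_E$ be the closure of $\bigcup_wf_w(E)$. These subgroups form a directed system with union $K$, and each is preserved by $f_x$ for every letter $x$. Let $F$ be the free group on the $x_\alpha$, acting on $N$ through the lifts $\tilde x_\alpha$. By Lemma~\ref{lem:error}, for large $E$ the maps $f_x$ and $f_{x^{-1}}$ induce inverse automorphisms of $\pi_{m-1}(X)/L_E$. So $F$ acts on this quotient.

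 Suppose $m=2$. The finitely generated groups $(\pi_1(X)/L_E)\rtimes F$ form a directed system of epimorphisms with limit $N\rtimes F\cong G\times_QF$. The limit is finitely presented by Citation~\ref{cit:123}, so it is attained, and some $L_E$ equals $K$.

 Suppose $m\ge3$. Then $M_E=K/L_E$ is a module over $N\rtimes F$. The kernel of $N\rtimes F\to G$ is normally generated by finitely many elements, one for each defining relator of $Q$. By Lemma~\ref{lem:error} these act trivially for large $E$, so then $M_E$ is a $G$-module. The direct limit of the $M_E$ is zero.

 Put $V^q=\varinjlim H^q(N;M_E)$. Since $N$ is of type $\F_{m-1}$, we have $V^q=0$ for $q<m$, and since $G$ is of type $\F_\infty$, we have $\varinjlim H^m(G;M_E)=0$. Since $Q$ is of type $\F_\infty$, the direct limit of the Lyndon--Hochschild--Serre spectral sequences has $E_2$-term $H^p(Q;V^q)$. It follows that $(V^m)^Q=0$.

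 Let $P$ be the module of cellular $(m-1)$-chains of the universal cover of $X$. It is finitely generated over $\Z N$, and by the Hurewicz Theorem $K$ is its submodule of cycles. Thus $H^m(N;M_E)$ is the cokernel of $\Hom_N(P,M_E)\to\Hom_N(K,M_E)$. A letter $x$ acts on it by $\varphi\mapsto f_x\circ\varphi\circ f_{x^{-1}}$, so the class of the projection $K\to M_E$ is $Q$-invariant. This class must therefore vanish in the limit. In other words, for some $E$ the projection $K\to K/L_E$ extends to $P$. Then $K/L_E$ is a finitely generated $\Z N$-module, and after enlarging $E$ we get $L_E=K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torelli}]
 We must show that $K$ is small. Take $r$ from Citation~\ref{cit:tavgen} and $E_0$ from Lemma~\ref{lem:equivariant}. For each $q\in Q$ choose $u_q\in W_r$ with value $q$, taking $u_1$ to be empty. By \eqref{eq:bounded}, the closure $K_0$ of $\bigcup_{u\in W_r}f_u(E_0)$ is small.

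 We claim there is a finite $E\subseteq K$ such that the following hold for all closed $L\supseteq E$, all $q\in Q$ and all letters $x$ and $y$:
 \begin{enumerate}
  \item[(a)] $Ly\supseteq K_0$;
  \item[(b)] if $Lu_qx=Lu_{qx}$, then $(Ly)u_qx=(Ly)u_{qx}$.
 \end{enumerate}
 We can arrange (a) because each $f_y(K_0)$ is small. For (b), write $u=u_{qx}$, let $\bar u$ be its formal inverse, and put $z=u_qx\bar u$. This word lies in $W_{2r+1}$ and has value $1$. As $q$, $x$ and $y$ vary, the three families
 $$(u\bar u,\ \text{empty word})\text{,}\qquad(yzu,\ yu_qx)\text{,}\qquad(zy,\ yz)$$
 are uniform, by Lemmas~\ref{lem:steinberg} and~\ref{lem:central}. Let $E$ work for all three. If $Lu_qx=Lu$ then $Lz=Lu\bar u=L$, and so $Lyu_qx=Lyzu=Lzyu=Lyu$. This proves the claim.

 By Lemma~\ref{lem:equivariant} there are words $w_1,\dots,w_n$ in the letters such that $E$ lies in the closure of $\bigcup_if_{w_i}(E_0)$. Let $Z$ be the finite set of pairs $(q,x)$ where $x$ is a letter of some $w_i$ and $q$ is the value of the prefix preceding it. Define
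 $$\mathcal S=\{L\text{ closed}\mid L\supseteq K_0\text{, and }Lu_qx=Lu_{qx}\text{ for all }(q,x)\in Z\}\text{.}$$
 The family $\mathcal S$ has a small member, namely the closure of $K_0$ together with error sets for the finitely many pairs $(u_qx,u_{qx})$.

 Let $L\in\mathcal S$. Reading $w_i$ letter by letter, we get $Lw_i=Lu_q$, where $q$ is the value of $w_i$. This contains $E_0$, since $L\supseteq K_0$. Hence $L\supseteq f_{w_i}(E_0)$ for all $i$, and so $L\supseteq E$. Now (a) and (b) say that $Ly\in\mathcal S$ for every letter $y$. By induction $Lw\in\mathcal S$ for every word $w$ in the letters. In particular $Lw\supseteq E_0$, that is, $L\supseteq f_w(E_0)$, for all $w$. So $L=K$. Applying this to the small member of $\mathcal S$ finishes the proof.
\end{proof}


\section{Main results}\label{sec:results}

Let $\I$ be any of $\I_g$, $\I_{g,1}$ and $\I_g^1$, and let $\Mod$ be the corresponding mapping class group. By Proposition~\ref{prop:torelli}, the invariant $\Sigma^{g-3}(\I)$ is defined.

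\begin{theorem}\label{thrm:sigma}
 For $g\ge4$, the invariant $\Sigma^{g-3}(\I)$ is the whole character sphere $S(\I)$.
\end{theorem}

\begin{proof}
 Put $m=g-3$, and first let $\I=\I_g^1$. By Proposition~\ref{prop:bp}, we can apply Corollary~\ref{cor:center} to the action on $\BP^1$. We obtain finitely many bounding pair maps $\zeta_1,\dots,\zeta_n$, each of genus between $1$ and $g-2$, such that any discrete character that is non-zero on all of them has kernel of type $\F_m$.

 Let $Z$ be the complement of $\Sigma^m(\I)$ in $S(\I)$. It is closed and $\Sp_{2g}(\Z)$-invariant by Citation~\ref{cit:sig}. Suppose it is non-empty. By Lemma~\ref{lem:discrete} it contains some $[\chi]$ with $\chi$ discrete, and by Lemma~\ref{lem:generic} we may assume that $\chi(\zeta_i)\ne0$ for all $i$. Then $\ker\chi$ is of type $\F_m$, so $[\chi]\in\Sigma^m(\I)$ by Citation~\ref{cit:sig}. This contradiction shows that $Z$ is empty.

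 Now let $\I$ be $\I_g$ or $\I_{g,1}$. The preimage of $[\I,\I]$ in $\I_g^1$ contains the commutator subgroup of $\I_g^1$, so it is of type $\F_m$ by the first case. The kernel of $\I_g^1\to\I$ is of type $\F_\infty$, so $[\I,\I]$ is of type $\F_m$ by Citation~\ref{cit:ext}. Hence $\Sigma^m(\I)=S(\I)$ by Citation~\ref{cit:sig}.
\end{proof}

\begin{theorem}\label{thrm:johnson}
 For $g\ge4$, every subgroup of $\I$ that contains a term of the lower central series of $\I$ is of type $\F_{g-3}$. In particular, for $g\ge5$ the Johnson kernel and all other terms of the Johnson filtration are finitely presented.
\end{theorem}

\begin{proof}
 Combine Theorem~\ref{thrm:sigma} with Lemma~\ref{lem:nilpotent}, and recall that $J_k\ge\gamma_k(\I)$.
\end{proof}

\begin{corollary}\label{cor:classify}
 Let $1\le m\le g-3$, and let $\Gamma\le\Mod$ contain $\gamma_k(\I)$ for some $k$. Then $\Gamma$ is of type $\F_m$ if and only if its image in $\Sp_{2g}(\Z)$ is of type $\F_m$.
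\end{corollary}

\begin{proof}
 The kernel $\Gamma\cap\I$ is of type $\F_m$ by Theorem~\ref{thrm:johnson}, so Citation~\ref{cit:ext} applies.
\end{proof}

A \emph{framed mapping class group} of $S_g^1$ is the stabilizer in $\Mod_g^1$ of a homotopy class of nowhere vanishing vector fields. Calderon and Salter proved that these groups are finitely generated for $g\ge5$ \cite{calderon23}.

\begin{corollary}\label{cor:framed}
 For $g\ge4$, the framed mapping class groups of $S_g^1$ are of type $\F_{g-3}$. In particular they are finitely presented for $g\ge5$.
\end{corollary}

\begin{proof}
 The homotopy classes of such vector fields form a torsor over $H^1(S_g^1;\Z)$. The group $\I_g^1$ acts on it by translations, through the Chillingworth homomorphism, whose image has finite index \cite{johnson80}. So a stabilizer $\Gamma$ contains $\gamma_2(\I_g^1)$. Moreover $\I_g^1$ has finitely many orbits, so the image of $\Gamma$ has finite index in $\Sp_{2g}(\Z)$. Now apply Corollary~\ref{cor:classify}.
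\end{proof}

\begin{remark}
 Some bound in terms of $g$ is necessary. By \cite{gaifullin22}, the Johnson kernel of $S_g$ is not of type $\F_{2g-3}$, so the largest $m$ for which it is of type $\F_m$ satisfies $g-3\le m\le2g-4$. We do not know the exact value. The poset $\BP$ has dimension only $g-3$, so reaching $m=g-2$, and with it finite presentability in genus $4$, seems to require a further idea.
\end{remark}

\end{document}
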